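\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bn}{\mathbf n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Failure of the Harris criterion for columnar disorder]
{Fractional moment bounds and the failure of the Harris criterion for Ising models with columnar disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nearest-neighbor Ising ferromagnet on $\Z^d\times\Z$ with quenched couplings that are IID along $\Z^d$ and constant in the last direction. This is the classical counterpart of the random transverse-field Ising model. According to the Harris criterion, weak disorder is relevant for $d\le3$, marginal for $d=4$ and irrelevant for $d\ge5$. We prove that disorder is relevant in every dimension $d\ge3$, whatever its strength. The criterion therefore gives the wrong answer in all the dimensions in which it predicts irrelevance. More precisely, for every $d\ge1$ either the Griffiths dynamical exponent diverges at the critical point, or the tunneling rate between the two ordered states is $O(\delta^2)$ at distance $\delta$ from the critical point. For $d\ge3$ the pure model has neither property.

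The alternative comes from comparing fractional moments of the correlation length of a tube under two disorder laws. To see that the pure model violates it, we improve the classical quadratic lower bound on the cost of an interface by a power of $\delta$. The improvement rests on an inequality, valid for all Ising ferromagnets, that controls energy correlations at long distance by those at distance one.
\end{abstract}

\maketitle

\section{Introduction}

In the Ising model with columnar disorder, spins sit on $\Z^d\times\Z$, and the ferromagnetic couplings are random in the first $d$ coordinates and constant in the last one. It describes a magnet with parallel line defects. If the last coordinate is read as imaginary time, it is a discretization of the $d$-dimensional quantum Ising model with random bonds and random transverse fields. For $d=1$ it is the model of McCoy and Wu \cite{MW}.

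The model has a paramagnetic phase and an ordered phase. In the paramagnetic phase there are rare regions of $\Z^d$ in which the couplings are strong enough to produce order locally. Such a region stays correlated, along the columns, over a length exponential in its volume. Its probability is exponentially small in the same volume. The averaged correlation along a column is therefore expected to decay like a power $t^{-d/z}$, where $z$ is the \emph{Griffiths dynamical exponent}.

The basic question is whether weak disorder changes the critical behavior. The \emph{Harris criterion} \cite{Harris} compares the fluctuations of the average coupling in a correlation volume with the distance from criticality. It predicts that disorder is relevant if $d\nu<2$ and irrelevant if $d\nu>2$. Here $\nu$ is the correlation length exponent of the pure model and $d$ is the number of directions in which the disorder varies. For our model $\nu=1/2$ when $d\ge3$ \cite{DP}, so the prediction is irrelevance for $d\ge5$.

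\medskip

The earlier work closest to ours falls into three groups.
\begin{enumerate}
\item For \emph{pinning models} the criterion has been verified completely. Irrelevance was proven in \cite{Alex,Ton}. In the relevant regime, the smoothing inequality of Giacomin and Toninelli \cite{GT} shows that the critical exponent changes. Derrida, Giacomin, Lacoin and Toninelli \cite{DGLT} proved that the critical point moves, by means of fractional moments and a change of measure. The marginal case was settled in \cite{GLT,BL}.

\item For \emph{lattice spin systems} general results are scarce, as is pointed out in \cite{DGLT}. Chayes, Chayes, Fisher and Spencer \cite{CCFS} proved that a finite-size correlation length of a disordered system has exponent at least $2/d$. Aizenman and Wehr \cite{AW} proved that disorder rounds first order transitions in dimension at most two. Neither result casts doubt on irrelevance when $d\nu>2$.

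\item For \emph{columnar disorder} the case $d=1$ can be analyzed by free fermion methods \cite{MW,Fisher}. For $d\ge2$ both phases are known to exist \cite{CK}. Numerical renormalization at strong disorder indicates that $z$ diverges at the critical point \cite{MMHF,KI}. Vojta, Igo and Hoyos \cite{VH,VIH} argued heuristically that, above the upper critical dimension $d_c$, this divergence is governed by the condition $d_c\nu<2$ and not by $d\nu<2$. Here $d_c\nu=3/2$, so their argument suggests that rare regions may destabilize a critical point that is stable in perturbation theory. We know of no proof of this in the literature.
\end{enumerate}

\medskip

We prove that for every $d\ge3$ the critical behavior of the disordered model differs from that of the pure one (Corollary~\ref{cor:main}). In particular the Harris criterion fails for every $d\ge5$, and disorder is relevant in the marginal dimension $d=4$. The interaction is nearest-neighbor, and the disorder need be neither small nor large.

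The proof identifies the exponent that should replace $d\nu$. Suppose that the two ordered states of a tube of cross-section $L^d$ mix over a length $\exp(\delta^\mu L^d)$, where $\delta$ is the distance from criticality. We show, in every dimension, that the disordered model has either $z\to\infty$ or $\mu\ge2$. Disorder is thus relevant as soon as the pure model has $\mu<2$. When hyperscaling holds, $\mu=d\nu$ and this is the condition of Harris. Above the upper critical dimension $\mu$ is expected to stay at $3/2$ while $d\nu$ grows. Most of the paper is devoted to proving that $\mu<2$ for the pure model when $d\ge3$.

Two questions are left open. We do not decide which of the two alternatives occurs, although we expect that $z\to\infty$. Also, for $d=2$ our result gives relevance only if one grants that the three-dimensional Ising model has $\mu<2$. The numerical value is $\mu\approx1.26$.

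\section{Model and main results}

Let $d\ge1$ and $D:=d+1$. We write $|\cdot|$ for the supremum norm. To each vertex $x$ and each edge $\{x,z\}$ of $\Z^d$ we attach positive couplings $J_x$ and $J_{xz}$. The spins $\sigma_{(x,t)}=\pm1$ have the formal Gibbs weight
\begin{equation}
\exp\Big(\sum_{t\in\Z}\sum_{\{x,z\}}J_{xz}\,\sigma_{(x,t)}\sigma_{(z,t)}
+\sum_{t\in\Z}\sum_xJ_x\,\sigma_{(x,t)}\sigma_{(x,t+1)}\Big).
\end{equation}
The infinite volume states with free and with plus boundary condition are denoted by $\langle\cdot\rangle$ and $\langle\cdot\rangle^+$.

Under $\bbP_h$, with expectation $\bbE_h$, the couplings are IID with law $\nu_h$. The control parameter $h$ ranges in an open interval, and $\nu_h$ is stochastically nondecreasing in $h$. The critical point is
\begin{equation}
h_c:=\sup\{h:\ \bbE_h\langle\sigma_0\rangle^+=0\}.
\end{equation}
We assume that $h_c$ lies inside the interval and that the relative entropy satisfies
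\begin{equation}\label{eq:H}
H(\nu_{h'}\,|\,\nu_h)\le C_\nu\,(h'-h)^2
\qquad\text{for $h,h'$ in a neighborhood of $h_c$.}
\end{equation}
Condition \eqref{eq:H} expresses that disorder is present. It holds in the following examples.
\begin{itemize}
\item $J=h\xi$, where $h$ is the inverse temperature and $\xi$ has a Gamma law of mean one and any variance $v>0$. The entropy equals $v^{-1}(h'/h-1-\log(h'/h))$. For $d\ge2$ one has $0<h_c<\infty$ \cite{CK}.
\item $J=f(h+\sqrt v\,\omega)$, with $\omega$ standard Gaussian and $f$ positive and increasing. The range of $f$ may be an arbitrarily short interval.
\item $J$ takes two fixed values, and $h\in(0,1)$ is the probability of the larger one.
\end{itemize}

We use two observables. The first is the averaged correlation along a column, together with its decay exponent:
\begin{equation}
A_h(t):=\bbE_h\langle\sigma_{(0,0)}\sigma_{(0,t)}\rangle,
\qquad
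\kappa(h):=\liminf_{t\to\infty}\frac{-\log A_h(t)}{\log t}\in[0,\infty].
\end{equation}
The Griffiths dynamical exponent is $z(h)=d/\kappa(h)$. By the Griffiths inequalities, $\kappa(\cdot)$ is nonincreasing.

For the second, let $\Lambda_L:=\{1,\dots,L\}^d$ and consider the tube $\Lambda_L\times\Z$ with free boundary condition. For $t\ge0$ define the matrix
\begin{equation}
K_t(x,z):=\langle\sigma_{(x,0)}\sigma_{(z,t)}\rangle_{\Lambda_L\times\Z},
\qquad x,z\in\Lambda_L .
\end{equation}
The correlation length $T_L$ of the tube and the \emph{tunneling rate} $\tau(h)$ are given by
\begin{equation}\label{eq:T}
\frac1{T_L}:=-\lim_{t\to\infty}\frac1t\log\Tr K_t,
\qquad
\tau(h):=\limsup_{L\to\infty}\frac1{L^d}\,\bbE_h\log(1\vee T_L).
\end{equation}
In quantum language, $1/T_L$ is the splitting of the two lowest energy levels. In classical language, $\tau$ plays the role of the surface tension of an interface orthogonal to the columns.

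\medskip

In the \emph{pure model} all couplings equal $\beta$. We denote by $\beta_c$ its critical point, by $m(\beta)$ its spontaneous magnetization and by $G_\beta(u):=\langle\sigma_0\sigma_u\rangle$ its two-point function. We write $\kappa_0(\beta)$ and $\tau_0(\beta)$ for the pure versions of $\kappa$ and $\tau$. The following statement collects the known facts we use. Appendix~\ref{sec:Apure} explains how (2) and (4) follow from the references.

\begin{theorem}\label{th:known}
Let $d\ge3$. There exist $c,C>0$, depending only on $d$, such that the following hold for $\beta_c\le\beta\le\beta_c+1$.
\begin{enumerate}
\item $m(\beta)^2\ge c(\beta-\beta_c)$ \cite{ABF}, and $m(\beta)\to m(\beta_c)=0$ as $\beta\searrow\beta_c$ \cite{AF,ADS}.
\item $G_\beta(u)\le m(\beta)^2+C(1+|u|)^{2-D}$ for every $u$ \cite{FSS,MMS}.
\item $G_{\beta_c}(u)\ge c\,|u|^{2-D}/\log|u|$ for $|u|\ge2$ \cite{DP}.
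\item If $\beta>\beta_c$ and $Q_L:=\{1,\dots,L\}^D$ has free boundary condition, then \cite{Pis,Bod05,Bod06}
\[
\liminf_{L\to\infty}\frac1{L^{2D}}\sum_{u,v\in Q_L}\langle\sigma_u\sigma_v\rangle_{Q_L}\ge m(\beta)^2 .
\]
\end{enumerate}
\end{theorem}

Our first result holds in every dimension. Let $\kappa_-:=\lim_{h\nearrow h_c}\kappa(h)$.

\begin{theorem}\label{th:alt}
Let $d\ge1$ and assume \eqref{eq:H}. One of the following occurs.
\begin{itemize}
\item[(A)] $\kappa_-=0$, that is, $z(h)\to\infty$ as $h\nearrow h_c$. In this case $A_{h_c}(t)$ is not $O(t^{-\gamma})$ for any $\gamma>0$. Moreover the averaged susceptibility $\sum_u\bbE_h\langle\sigma_0\sigma_u\rangle$ is infinite on a whole interval $(h_0,h_c)$, on which the magnetization is zero.
\item[(B)] $\kappa_->0$, and for all small $\delta>0$
\begin{equation}\label{eq:smooth}
\tau(h_c+\delta)\le\frac{(d+1)\,C_\nu}{\kappa_-}\,\delta^2 .
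\end{equation}
\end{itemize}
\end{theorem}

For the surface tension of the pure model, the argument of Bricmont, Lebowitz and Pfister \cite{BLP,LP} gives a derivative in $\beta$ of at least $2m(\beta)^2$. With Theorem~\ref{th:known}(1), this yields a lower bound of order $\delta^2$. That is exactly the order allowed by \eqref{eq:smooth}, so more is needed.

\begin{theorem}\label{th:pure}
Let $d\ge3$. There exists $c>0$ such that, for the pure model at $\beta=\beta_c+\delta$ and all small $\delta>0$,
\begin{equation}
\liminf_{L\to\infty}\frac1{L^d}\log T_L\ \ge\ c\,\frac{\delta^{\,2-1/(2D)}}{|\log\delta|^4}.
\end{equation}
\end{theorem}

We have not tried to optimize the exponent. All that matters below is that it is smaller than $2$.

\begin{corollary}\label{cor:main}
Let $d\ge3$. The pure model satisfies both
\begin{equation}\label{eq:two}
\kappa_0(\beta)\ge d-1\ \text{ for }\beta\le\beta_c
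\qquad\text{and}\qquad
\tau_0(\beta_c+\delta)\ge\delta^{\,2-1/(3D)}\ \text{ for small }\delta>0.
\end{equation}
Every disordered model satisfying \eqref{eq:H} has either $\kappa(h_c)=0$ or $\tau(h_c+\delta)=O(\delta^2)$. Hence disorder changes at least one of the two critical exponents in \eqref{eq:two}, however weak it is.
\end{corollary}

The first bound in \eqref{eq:two} is Theorem~\ref{th:known}(2) at $\beta_c$, together with monotonicity in $\beta$. The rest is immediate from Theorems~\ref{th:alt} and \ref{th:pure}.

\subsection{The fractional moment bound}

Polynomial decay of $A_h$ bounds a fractional moment of $T_L$. A change of measure then transfers the information to another value of $h$. Fractional moments and tilting are used together in \cite{DGLT}, and the idea of paying an entropy of order $\delta^2$ per site for a supercritical region comes from \cite{GT}. The next statement can be seen as a rigorous form of the optimal fluctuation computation of \cite{VH,VIH}.

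\begin{proposition}\label{prop:frac}
For all $h,h'$ and every $0<\gamma<\kappa(h)$,
\begin{equation}\label{eq:frac}
\gamma\,\tau(h')\le(d+1)\,H(\nu_{h'}\,|\,\nu_h).
\end{equation}
\end{proposition}

\begin{proof}
Choose $\gamma'\in(\gamma,\kappa(h))$, so that $A_h(t)\le Ct^{-\gamma'}$ for all $t\ge1$. By \eqref{eq:trace}, $\Tr K_t\ge e^{-1}$ on the event $\{T_L\ge t\}$. The Markov and Griffiths inequalities give
\[
\bbP_h(T_L\ge t)\le e\,\bbE_h\Tr K_t\le e\,L^dA_h(t)\le eC\,L^d\,t^{-\gamma'} .
\]
Hence $\bbE_h[(1\vee T_L)^\gamma]\le C'L^d$, with $C'$ independent of $L$. The variable $T_L$ depends on at most $(d+1)L^d$ couplings. By the entropy inequality,
\[
\gamma\,\bbE_{h'}\log(1\vee T_L)\le\log\bbE_h\big[(1\vee T_L)^\gamma\big]+(d+1)L^d\,H(\nu_{h'}\,|\,\nu_h).
\]
Divide by $L^d$ and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alt}]
Suppose that $\kappa_->0$ and take $0<\gamma<\kappa_-$. Then $\gamma<\kappa(h)$ for every $h<h_c$. Apply \eqref{eq:frac} with $h'=h_c+\delta$, use \eqref{eq:H}, and let $h\nearrow h_c$ and $\gamma\nearrow\kappa_-$. This gives \eqref{eq:smooth}.

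Suppose instead that $\kappa_-=0$. Then $\kappa(h_c)=0$ by monotonicity, and $\kappa(h)<1$ on an interval $(h_0,h_c)$. The sequence $A_h(\cdot)$ is nonincreasing by Appendix~\ref{sec:Atransfer}. If it were summable, $tA_h(t)$ would be bounded and we would have $\kappa(h)\ge1$. So the susceptibility is infinite on $(h_0,h_c)$.
\end{proof}

\subsection{The pure model: sketch of the proof}

Fix two sites $a$ and $b$ of the tube, far apart along the columns. For sites $u,v$ set
\begin{equation}\label{eq:D}
\cD(u,v):=\langle\sigma_a\sigma_b\sigma_u\sigma_v\rangle-\langle\sigma_a\sigma_b\rangle\langle\sigma_u\sigma_v\rangle\ \ge0 .
\end{equation}
The derivative of $\langle\sigma_a\sigma_b\rangle$ in $\beta$ is the sum of $\cD$ over the edges. Ginibre's inequality bounds $\cD(u,v)$ from below by the variation of the ratio $\langle\sigma_a\sigma_\cdot\rangle/\langle\sigma_b\sigma_\cdot\rangle$ between $u$ and $v$. Along a column these variations telescope. This is the mechanism of \cite{BLP,LP}, and it corresponds to $\partial_\beta\tau_0\gtrsim m^2$.

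If $u$ and $v$ are at vertical distance $r$, the same telescoping gives $r$ times as much. We show that, when $D\ge4$, replacing such distant pairs by neighboring ones costs only logarithms, as long as $r$ is a small power of $1/m$. The gain is therefore almost a full factor $r$. The replacement is made by Proposition~\ref{prop:local} below, which is in the spirit of the inequality of Aizenman and Graham \cite{AG}. Its form is chosen so that it remains useful in the ordered phase, where the two-point function does not decay.

To pass from a derivative to a bound on $T_L$, we follow the distance at which the correlation has dropped to half of its plateau value $m^2$. Doubling this distance costs a constant factor in the correlation. An increase of $\beta$ of order $(m^2rL^d)^{-1}$, up to logarithms, recovers that factor.

\section{The pure model for $d\ge3$}

In this section $c,C,c_1,\dots$ are positive constants depending only on $d$, and $\delta$ is small. We use the following two statements, which are proven in Section~\ref{sec:general}. They concern an arbitrary finite graph with couplings $J_{uv}\ge0$, two-point function $G(u,v)$, and two fixed vertices $a\ne b$ that define $\cD$ through \eqref{eq:D}. The first one is classical: the two bounds are due to Ginibre \cite{Gin} and Lebowitz \cite{Leb}.

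\begin{lemma}\label{lem:gin}
For all vertices $u,v$,
\[
\big|G(a,u)G(b,v)-G(a,v)G(b,u)\big|\le\cD(u,v)\le G(a,u)G(b,v)+G(a,v)G(b,u).
\]
\end{lemma}

\begin{proposition}\label{prop:local}
Let $y$ be a vertex and $B$ a nonempty set of vertices. Let $g(v)$ be the correlation between $y$ and $v$ for some other couplings $0\le J'_{uv}\le J_{uv}$. Assume that $g_*:=\min_Bg>0$, and set $\chi_B:=\max_{k\in B}\sum_{l\in B}G(k,l)$. Then
\begin{equation}\label{eq:local}
\sum_{k\in B}\cD(k,y)\le\frac{4\chi_B\,(2+\log_2|B|)}{g_*}
\sum_{u,v}J_{uv}\,g(v)\,G(v,y)\,\cD(u,v),
\end{equation}
where $|B|$ is the cardinality of $B$ and the last sum is over ordered pairs.
\end{proposition}

If $g$ has finite support, all sums in \eqref{eq:local} are finite. Both statements then extend to the infinite tube by taking the limit of finite portions of it.

\begin{proof}[Proof of Theorem~\ref{th:pure}]
Fix $\varepsilon:=10^{-7}$. We first find an interval on which the magnetization is almost constant. Divide $[\beta_c+\delta/2,\beta_c+\delta]$ into $\lceil3|\log\delta|/\log(1+\varepsilon)\rceil$ intervals of equal length. On the whole range $\delta^2\le m(\beta)^2\le1$, by Theorem~\ref{th:known}(1). Hence one of these intervals, say $[\beta_1,\beta_2]$, satisfies
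\begin{equation}\label{eq:interval}
m(\beta_2)^2\le(1+\varepsilon)\,m(\beta_1)^2,
\qquad
\beta_2-\beta_1\ge\frac{c\,\delta}{|\log\delta|}.
\end{equation}
From now on $m:=m(\beta_1)$, and
\begin{equation}
R:=\lfloor1/m\rfloor,\qquad r:=\lfloor m^{-1/D}\rfloor,\qquad F:=\frac{m^2\,r}{(\log R)^3}.
\end{equation}
Since $m\to0$ as $\delta\to0$, both $r$ and $R/r$ are large.

Define the averaged correlation
\[
\bar K_\beta(t):=L^{-2d}\sum_{x,z\in\Lambda_L}K_t(x,z).
\]
It is nondecreasing in $\beta$. As a function of $t$ it is nonincreasing, convex and log-convex (Appendix~\ref{sec:Atransfer}).

By Theorem~\ref{th:known}(2) we can fix an integer $t_0\ge4r$, independent of $L$, such that
\begin{equation}\label{eq:up}
K_{t_0}(x,x)\le(1+2\varepsilon)\,m^2
\qquad\text{for all }x\in\Lambda_L,\ \beta\in[\beta_1,\beta_2].
\end{equation}
The matrix $K_{t_0}$ is positive semidefinite, so the same bound holds for $\bar K_\beta(t_0)$.

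The average in Theorem~\ref{th:known}(4) is at most
\[
L^{-2}\sum_{i,j=1}^L\bar K_\beta(|i-j|)\le\frac{8t_0}L+\bar K_\beta(4t_0).
\]
We use this at $\beta_1$ and then use monotonicity in $\beta$. For $L$ large we obtain
\begin{equation}\label{eq:low}
\bar K_\beta(4t_0)\ge(1-\varepsilon)\,m^2
\qquad\text{for all }\beta\in[\beta_1,\beta_2].
\end{equation}

The main estimate is the following. Its proof is given at the end of this section.

\begin{lemma}\label{lem:der}
Let $\delta$ be small and let $L$ be large, depending on $\delta$. If $\beta\in[\beta_1,\beta_2]$ and $t$ are such that $m^2/5\le\bar K_\beta(t)\le m^2/2$, then
\[
\partial_\beta\bar K_\beta(t)\ge c_1\,m^2F\,L^d .
\]
\end{lemma}

Set $\Delta:=(c_1FL^d)^{-1}$ and $s_n:=(2^n+1)t_0$. We claim that
\begin{equation}\label{eq:induction}
\bar K_{\beta_1+n\Delta}(s_n)\ge m^2/2
\qquad\text{whenever }\beta_1+n\Delta\le\beta_2 .
\end{equation}
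For $n=0$ this follows from \eqref{eq:low}. Assume it for $n$, and note that $s_n$ is the midpoint of $t_0$ and $s_{n+1}$. At $\beta=\beta_1+n\Delta$, log-convexity and \eqref{eq:up} give
\[
\bar K_\beta(s_{n+1})\ge\frac{\bar K_\beta(s_n)^2}{\bar K_\beta(t_0)}\ge\frac{m^2}5 .
\]
By Lemma~\ref{lem:der}, this quantity increases in $\beta$ at rate at least $m^2/\Delta$ until it reaches $m^2/2$. So \eqref{eq:induction} holds for $n+1$.

Take $n=\lfloor(\beta_2-\beta_1)/\Delta\rfloor$. By monotonicity in $\beta$ and by \eqref{eq:spec}, at $\beta=\beta_c+\delta$ we have $m^2/2\le e^{-s_n/T_L}$. Hence $T_L\ge2^n/\log(2/m^2)$, and
\[
\liminf_{L\to\infty}\frac{\log T_L}{L^d}\ge c_1(\log2)\,F\,(\beta_2-\beta_1).
\]
Since $m^2\ge c\delta$, we have $F\ge c\,\delta^{1-1/(2D)}|\log\delta|^{-3}$. Together with \eqref{eq:interval}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:der}]
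Fix $\beta$ and $t$ as in the statement and drop $\beta$ from the notation. By \eqref{eq:low}, $t>4t_0$. In this proof $G(\cdot,\cdot)$ is the two-point function of the tube.

\smallskip
\emph{Step 1: most columns behave like the average.}
With the notation of Appendix~\ref{sec:Atransfer}, let $\varphi_x:=P^{t_0/2}f_x$, and let $\bar\varphi$ be the average of $\varphi_x$ over $x\in\Lambda_L$. For $i\ge t_0$,
\[
K_i(x,z)=(\varphi_x,P^{i-t_0}\varphi_z),\qquad \bar K(i)=(\bar\varphi,P^{i-t_0}\bar\varphi).
\]
By \eqref{eq:up} and \eqref{eq:low},
\[
L^{-d}\sum_x\|\varphi_x-\bar\varphi\|^2=L^{-d}\Tr K_{t_0}-\bar K(t_0)\le3\varepsilon m^2 .
\]
Call $x$ \emph{good} if $\|\varphi_x-\bar\varphi\|^2\le30\,\varepsilon m^2$. At least nine tenths of the sites of $\Lambda_L$ are good. Since $P$ is a contraction, for good $x,z$ and $i\ge t_0$ we have
\begin{equation}\label{eq:good}
|K_i(x,z)-\bar K(i)|\le2\sqrt{30\,\varepsilon(1+2\varepsilon)}\;m^2\le m^2/100 .
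\end{equation}

Choose good sites $o,o'$ and let $a:=(o,0)$ and $b:=(o',t)$. We will show that
\begin{equation}\label{eq:goal}
\partial_\beta G(a,b)\ge c\,m^2F\,L^d .
\end{equation}
The lemma follows by averaging over $o$ and $o'$, because the derivative is nonnegative for the pairs that are not good.

\smallskip
\emph{Step 2: a lower bound at distance $r$.}
Set $\rho(u):=G(a,u)/G(b,u)$. Let $u=(x,i)$, with $x$ good and $t_0\le i\le t-t_0$. By \eqref{eq:good}, both $G(a,u)$ and $G(b,u)$ are at least $0.19\,m^2$. Lemma~\ref{lem:gin} then gives, for any two such sites,
\begin{equation}\label{eq:wron}
\cD(u,v)\ge\frac{m^4}{30}\,|\rho(u)-\rho(v)| .
\end{equation}

If moreover $i\le2t_0$, then $G(a,u)\ge0.98\,m^2$. By convexity of $\bar K$,
\[
G(b,u)\le\bar K(t-2t_0)+\frac{m^2}{100}
\le\bar K(t)+\bar K(t_0)-\bar K(3t_0)+\frac{m^2}{100}\le0.53\,m^2 .
\]
Hence $\rho(x,i)\ge1.8$ for $t_0\le i\le2t_0$. Exchanging the roles of $a$ and $b$, we get $\rho(x,i)\le0.6$ for $t-2t_0\le i\le t-t_0$.

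Let $I$ be the set of integers in $[t_0+2r,\,t-t_0-2r]$. Take good sites $x,z$ and $r\le j\le2r$. By \eqref{eq:wron} and the triangle inequality,
\begin{equation}\label{eq:tele}
\sum_{i\in I}\sum_\pm\cD\big((z,i\pm j),(x,i)\big)
\ge\frac{m^4}{30}\sum_{i\in I}\big[\rho(z,i-j)-\rho(z,i+j)\big]
\ge\frac{m^4}{30}\,2j .
\end{equation}
For the last step, note that the sum telescopes. It leaves $2j$ terms with a plus sign at heights in $[t_0,2t_0]$, and $2j$ terms with a minus sign at heights in $[t-2t_0,t-t_0]$.

Let $\Lambda'$ be the set of sites of $\Lambda_L$ at distance more than $R$ from its complement. Define
\[
Y:=\Lambda'\times I,
\qquad
B_0:=\{(w,j)\in\Z^d\times\Z:\ |w|\le r,\ r\le|j|\le2r\}.
\]
For $L$ large there are at least $\frac12(2r+1)^dL^d$ pairs of good sites $(x,z)$ with $x\in\Lambda'$ and $|x-z|\le r$. Sum \eqref{eq:tele} over these pairs and over $j$. Since $\cD\ge0$,
\begin{equation}\label{eq:far}
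\sum_{y\in Y}\ \sum_{k\in y+B_0}\cD(k,y)\ge c\,m^4\,r^{D+1}L^d .
\end{equation}

\smallskip
\emph{Step 3: from distance $r$ to distance one.}
For each $y\in Y$ we apply Proposition~\ref{prop:local} with $B=y+B_0$. We take $J'=\beta_c$ on the edges inside the box $y+[-R,R]^D$, which is contained in the tube, and $J'=0$ elsewhere. Call $g_y$ the corresponding function $g$. Three quantities have to be estimated.

First, $R^{3-D}\le1/R\le2r^{-D}$. So Theorem~\ref{th:known}(3) and Lemma~\ref{lem:box} give
\[
g_*\ge\frac{c\,r^{2-D}}{\log r}-CR^{3-D}\ge\frac{c'\,r^{2-D}}{\log r}.
\]
Second, by Theorem~\ref{th:known}(2) and \eqref{eq:interval},
\[
\chi_B\le\sum_{|w|\le4r}G_\beta(w)\le C\,(r^2+m^2r^D)\le C'r^2 .
\]
Third, for every site $v$, again by Theorem~\ref{th:known}(2) and because $D\ge4$,
\[
\sum_{y\in Y}g_y(v)\,G(v,y)\le\sum_{|w|\le R}G_{\beta_c}(w)\,G_\beta(w)\le C\,(\log R+m^2R^2)\le C'\log R .
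\]
Summing \eqref{eq:local} over $y\in Y$, and using \eqref{eq:russo}, we obtain
\[
\sum_{y\in Y}\ \sum_{k\in y+B_0}\cD(k,y)
\le C\,r^D(\log R)^3\sum_{\text{edges }\{u,v\}}\cD(u,v)
\le C\,r^D(\log R)^3\,\partial_\beta G(a,b).
\]
Comparison with \eqref{eq:far} gives \eqref{eq:goal}.
\end{proof}

\section{Energy correlations in general ferromagnets}\label{sec:general}

We work on a finite graph, with the random current notation of Appendix~\ref{sec:Acurrents}. For a set of vertices $S$, $G_S$ is the two-point function of the model restricted to $S$. It is set to zero if one of its arguments is not in $S$. Define
\begin{equation}
Q(u,v):=\bZ^{au,\,bv}[a\nlr b]\ \ge0 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:gin}]
The switching lemma \eqref{eq:switch} gives
\[
G(u,v)G(a,b)=\bZ^{uv\triangle ab,\,\emptyset}[a\lr b],
\qquad\text{so that}\qquad
\cD(u,v)=\bZ^{uv\triangle ab,\,\emptyset}[a\nlr b].
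\]
On the event $a\nlr b$, parity forces exactly one of $u,v$ to be connected to $b$. Switching that pair, we find
\begin{equation}\label{eq:DQ}
\cD(u,v)=Q(u,v)+Q(v,u).
\end{equation}
Next,
\[
Q(u,v)=G(a,u)G(b,v)-\bZ^{au,\,bv}[a\lr b].
\]
This yields the upper bound. In the last term all four vertices are connected, so switching the pair $uv$ shows that it is symmetric in $u$ and $v$. Hence
\[
Q(u,v)-Q(v,u)=G(a,u)G(b,v)-G(a,v)G(b,u),
\]
and the lower bound follows from \eqref{eq:DQ}.
\end{proof}

The proof of Proposition~\ref{prop:local} needs a converse to the Simon--Lieb inequality. We prove it at the end of this section.

\begin{lemma}\label{lem:rev}
Let $A$ be a set of vertices such that $G(a,l)\le2G(a,k)$ for all $k,l\in A$. Suppose that $\sum_{l\in A}G(k,l)\le\chi$ for all $k\in A$. Then, for every vertex $u$,
\[
\sum_{k\in A}G(u,k)\,G(k,a)\le4\chi\,G(u,a).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
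We decompose according to the cluster of $b$. Let $\pi(S):=\bZ^{\emptyset,\,by}[\cC(b)=S]$, which vanishes unless $y\in S$. By \eqref{eq:fact},
\begin{equation}\label{eq:Qpi}
Q(k,y)=\sum_S\pi(S)\,G_{S^c}(a,k).
\end{equation}

Fix $S$ with $y\in S$ and $a\notin S$, and set
\[
\phi(k):=G_{S^c}(a,k),
\qquad
\Psi(S):=\sum_{u\notin S,\ v\in S}J_{uv}\,g(v)\,\phi(u).
\]
Apply the Simon--Lieb inequality \eqref{eq:SL} to the couplings $J'$, and then use $J'\le J$. For $k\notin S$ this gives
\[
g(k)\le\sum_{u\notin S,\ v\in S}G_{S^c}(k,u)\,J_{uv}\,g(v).
\]
Let $A\subset B\setminus S$ be a set on which $\phi$ varies by a factor at most $2$. Multiply the last inequality by $\phi(k)$, sum over $k\in A$, and use Lemma~\ref{lem:rev} for the model on $S^c$. Since $G_{S^c}\le G$, we may take $\chi=\chi_B$ and we get
\begin{equation}\label{eq:class}
g_*\sum_{k\in A}\phi(k)\le4\chi_B\,\Psi(S).
\end{equation}

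Let $\phi^*:=\max_B\phi$ and $n:=\lceil\log_2|B|\rceil$. We apply \eqref{eq:class} to each of the $n$ sets
\[
\{k\in B:\ 2^{-j}\phi^*<\phi(k)\le2^{1-j}\phi^*\},\qquad1\le j\le n .
\]
The remaining vertices of $B$ contribute at most $|B|2^{-n}\phi^*\le\phi^*$ to the sum of $\phi$. This is bounded by \eqref{eq:class} applied to a single vertex. Therefore
\[
\sum_{k\in B}\phi(k)\le M\,\Psi(S),
\qquad
M:=\frac{4\chi_B\,(2+\log_2|B|)}{g_*}.
\]
Multiply by $\pi(S)$ and sum over $S$. By \eqref{eq:Qpi} and \eqref{eq:fact},
\begin{equation}\label{eq:mid}
\sum_{k\in B}Q(k,y)\le M\sum_{u,v}J_{uv}\,g(v)\ \bZ^{au,\,by}[a\nlr b,\ v\lr b].
\end{equation}

It remains to move the source from $y$ to $v$. We switch the pair $bv$, and this time decompose according to the cluster of $a$:
\begin{align*}
\bZ^{au,\,by}[a\nlr b,\ v\lr b]
&=\bZ^{au\triangle bv,\,vy}[a\nlr b,\ v\lr b]\\
&=\sum_S\bZ^{au,\,\emptyset}[\cC(a)=S]\;G_{S^c}(b,v)\,G_{S^c}(v,y)\\
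&\le G(v,y)\sum_S\bZ^{au,\,\emptyset}[\cC(a)=S]\;G_{S^c}(b,v)
\ =\ G(v,y)\,Q(u,v).
\end{align*}
Inserting this in \eqref{eq:mid} gives
\[
\sum_{k\in B}Q(k,y)\le M\sum_{u,v}J_{uv}\,g(v)\,G(v,y)\,Q(u,v).
\]
Exchanging $a$ and $b$ gives the same inequality with the two arguments of each $Q$ interchanged. We add the two inequalities and use \eqref{eq:DQ}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rev}]
Let $N:=|A\cap\cC(u)|$. By the switching lemma, the sum to be estimated equals $\bZ^{ua,\emptyset}[N]$. To bound the second moment we use the inequality
\begin{equation}\label{eq:pair}
\bZ^{ua,\emptyset}[k,l\in\cC(u)]\le G(u,k)G(k,l)G(l,a)+G(u,l)G(l,k)G(k,a),
\end{equation}
which is in \cite[Appendix~A]{AD}. We recall its proof, since we need it on a general graph.

The left-hand side equals $\bZ^{ka,\,uk}[l\lr k]$, so we may assume that $G(k,a)G(u,k)>0$. Under the probability measure $\bZ^{\emptyset,\emptyset}$, let $S=\cC(l)$ and
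\[
X_1:=\frac{G_{S^c}(k,a)}{G(k,a)},\qquad X_2:=\frac{G_{S^c}(u,k)}{G(u,k)} .
\]
Both variables take values in $[0,1]$. By \eqref{eq:fact} and \eqref{eq:switch},
\begin{gather*}
\bZ^{ka,\,uk}[l\lr k]=G(k,a)\,G(u,k)\ \bZ^{\emptyset,\emptyset}[1-X_1X_2],\\
\bZ^{\emptyset,\emptyset}[1-X_1]=\frac{G(k,l)G(l,a)}{G(k,a)},
\qquad
\bZ^{\emptyset,\emptyset}[1-X_2]=\frac{G(u,l)G(l,k)}{G(u,k)} .
\end{gather*}
Then \eqref{eq:pair} follows from $1-X_1X_2\le(1-X_1)+(1-X_2)$.

Summing \eqref{eq:pair} over $k,l\in A$ and using the two assumptions on $A$,
\[
\bZ^{ua,\emptyset}[N^2]\le2\sum_{k,l\in A}G(u,k)G(k,l)G(l,a)\le4\chi\ \bZ^{ua,\emptyset}[N].
\]
The measure $\bZ^{ua,\emptyset}$ has total mass $G(u,a)$. By the Cauchy--Schwarz inequality,
\[
\bZ^{ua,\emptyset}[N]^2\le G(u,a)\,\bZ^{ua,\emptyset}[N^2],
\]
and the lemma follows.
\end{proof}

\appendix

\section{Frequently used bounds}

\subsection{The transfer operator}\label{sec:Atransfer}

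In the tube, the layers $(\sigma_{(x,t)})_{x\in\Lambda_L}$ form a stationary reversible Markov chain. Let $P$ be its transition operator, acting on $L^2$ of the stationary law, with scalar product $(\cdot,\cdot)$. The transfer matrix is positive definite, because each $2\times2$ matrix $(e^{J_x\sigma\sigma'})$ is. Hence $P$ is a nonnegative self-adjoint contraction.

If $f_x$ denotes the spin at $x$, then $K_t(x,z)=(f_x,P^tf_z)$. In particular $K_t$ is positive semidefinite. Both $K_t(x,x)$ and $\bar K(t)$ have the form $\sum_iw_i\lambda_i^t$, with $w_i\ge0$ and $\lambda_i\in[0,1)$. So they are nonincreasing, convex and log-convex in $t$. The limit in \eqref{eq:T} exists, and $e^{-1/T_L}$ is the largest eigenvalue of $P$ on which some $f_x$ has a nonzero component. It follows that
\begin{equation}\label{eq:spec}
K_t(x,z)\le e^{-t/T_L}.
\end{equation}

Each layer separates the tube, so Simon's inequality \cite{Simon} gives $K_{t+s}\le K_tK_s$ entry by entry. Thus $\Tr K_{nt}\le\Tr(K_t^n)\le(\Tr K_t)^n$. Taking $n$-th roots and letting $n\to\infty$,
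\begin{equation}\label{eq:trace}
\Tr K_t\ge e^{-t/T_L}\qquad\text{for every }t\ge1 .
\end{equation}

In the pure model, correlations in the tube are smooth in $\beta$, because the top eigenvalue of the transfer matrix is simple. In a finite portion of the tube, $\partial_\beta G(a,b)$ is the sum of the nonnegative terms $\cD(u,v)$ over the edges. Keep a fixed finite set of edges, integrate in $\beta$ and pass to the limit. This shows that in the infinite tube
\begin{equation}\label{eq:russo}
\partial_\beta G(a,b)\ge\sum_{\text{edges }\{u,v\}}\cD(u,v).
\end{equation}

\subsection{Random currents}\label{sec:Acurrents}

We refer to \cite{Aiz} for this representation. A current $\bn$ on a finite graph assigns a nonnegative integer to each edge. Its weight is $w(\bn)=\prod_eJ_e^{\bn_e}/\bn_e!$, and $\partial\bn$ is the set of vertices of odd degree. Let $Z:=\sum_{\partial\bn=\emptyset}w(\bn)$. For sets of vertices $A,B$ and a function or an event $\Phi$, put
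\[
\bZ^{A,B}[\Phi]:=Z^{-2}\sum_{\partial\bn_1=A,\ \partial\bn_2=B}w(\bn_1)\,w(\bn_2)\,\Phi(\bn_1+\bn_2).
\]
The total mass is $\bZ^{A,B}[1]=\langle\sigma_A\rangle\langle\sigma_B\rangle$, where $\sigma_A:=\prod_{u\in A}\sigma_u$. We abbreviate $\{u\}\triangle\{v\}$ by $uv$. We write $u\lr v$ if $u$ and $v$ are joined by edges on which $\bn_1+\bn_2>0$, and $\cC(u)$ for the set of vertices joined to $u$.

The \emph{switching lemma} \cite{GHS,Aiz} states that
\begin{equation}\label{eq:switch}
\bZ^{A,B}[\Phi\,\ind_{u\lr v}]=\bZ^{A\triangle uv,\ B\triangle uv}[\Phi\,\ind_{u\lr v}].
\end{equation}
On the event $\cC(u)=S$ both currents vanish on the edges leaving $S$, so the sums factorize. If $A_1,B_1\subset S$ and $A_2,B_2\subset S^c$, then
\begin{equation}\label{eq:fact}
\bZ^{A_1\cup A_2,\ B_1\cup B_2}[\cC(u)=S]
=\bZ^{A_1,B_1}[\cC(u)=S]\ \langle\sigma_{A_2}\rangle_{S^c}\langle\sigma_{B_2}\rangle_{S^c}.
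\end{equation}
We also use the \emph{Simon--Lieb inequality} \cite{Simon,Lieb} in its edge form \cite{DT}. For $y\in S$ and $k\notin S$,
\begin{equation}\label{eq:SL}
G(k,y)\le\sum_{u\notin S,\ v\in S}G_{S^c}(k,u)\,J_{uv}\,G(v,y).
\end{equation}

\subsection{The pure two-point function}\label{sec:Apure}

We first recall how Theorem~\ref{th:known}(2) is obtained. The infrared bound \cite{FSS} says that, in a limit of periodic states, the Fourier transform of the two-point function is an atom at $0$ plus a density bounded by $C|p|^{-2}$. By comparison with the plus state, the atom is at most $m(\beta)^2$. The free state is dominated by the periodic one. So the average of $G_\beta(v-w)$ over $v,w\in[-n,n]^D$ is at most $m(\beta)^2+C(1+n)^{2-D}$. By the Messager--Miracle-Sol\'e inequalities \cite{MMS}, every term of this average is at least $G_\beta(u)$ when $|u|\ge2Dn$. It remains to take $n=\lfloor|u|/(2D)\rfloor$.

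For Theorem~\ref{th:known}(4), consider the random cluster representation on $Q_L$ with free boundary condition. Above the slab threshold, Pisztora \cite{Pis} proved that with probability tending to one there is a cluster of density at least $\theta-o(1)$. Here $\theta$ is the percolation probability of the free infinite volume measure. Bodineau proved that the slab threshold is $\beta_c$ \cite{Bod05} and that $\theta=m(\beta)$ \cite{Bod06}. Since $\langle\sigma_u\sigma_v\rangle_{Q_L}$ is the probability that $u$ and $v$ lie in the same cluster, the claim follows.

Finally, we compare the critical two-point function with the one in a box.

\begin{lemma}\label{lem:box}
Let $d\ge3$, $\beta=\beta_c$ and $R\ge4$. For $|k|\le R/2$,
\[
\langle\sigma_0\sigma_k\rangle_{[-R,R]^D}\ge G_{\beta_c}(k)-CR^{3-D}.
\]
\end{lemma}

\begin{proof}
We may assume $k\neq0$. In a large finite volume, raise the couplings of the $O(R^{D-1})$ edges leaving $[-R,R]^D$ from $0$ to $\beta_c$. The derivative of $\langle\sigma_0\sigma_k\rangle$ is the sum of $\cD(u,v)$ over these edges, with $a=0$ and $b=k$. By the upper bound in Lemma~\ref{lem:gin}, the Griffiths inequalities and Theorem~\ref{th:known}(2), each term is at most $CR^{2(2-D)}$. Integrate, and let the volume tend to infinity.
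\end{proof}

\end{document}
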